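\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notations}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ww}{\mathsf{w}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

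\title[Anomalous dissipation for supercritical NLS]{Anomalous dissipation and flexibility for supercritical Schr\"odinger equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=\pm|u|^{p-1}u$ on $\R^d$ and $\T^d$, $d\geq3$, when $p$ is a large odd integer. We show that solutions which are continuous in time with values in the energy space need not conserve the energy. On the torus, every positive continuous function of time is the energy of such a solution. The mass is the only constraint: every continuous path in a sphere of $L^2$, issued from a smooth function, is a uniform limit of such solutions with the same initial datum. The proof is a convex integration scheme in which the error is a real potential and the building blocks come from nonlinear geometric optics.
\end{abstract}

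\maketitle

\section{Introduction}

Let $M^d$ be $\R^d$ or $\T^d=\R^d/\Z^d$, with $d\geq3$, and let $p=2m+1$ be an odd integer. This paper deals with the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\omega|u|^{p-1}u,\qquad (t,x)\in[0,T]\times M^d,
\end{equation}
which is defocusing for $\omega=1$ and focusing for $\omega=-1$. Its smooth solutions conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
H(u)=\int_{M^d}\Big(\frac12|\nabla u|^2+\frac{\omega}{p+1}|u|^{p+1}\Big)dx .
\]
Both quantities are continuous on the energy space $X=H^1\cap L^{p+1}$.

\begin{defi}
A \emph{finite energy solution} is a function $u\in L^\infty([0,T];X)$ which satisfies \eqref{nls} in the sense of distributions. We call it \emph{strong} if $u\in\mathcal C([0,T];X)$.
\end{defi}

Every finite energy solution conserves the mass, because $\partial_tu\in L^\infty([0,T];X')$ can be paired with $u$. No such argument applies to the energy.

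\subsection{Anomalous dissipation}

Let $\omega=1$. For any $p$ and any datum in $X$, a compactness argument gives a global finite energy solution with $H(u(t))\leq H(u(0))$; see J.~Ginibre and G.~Velo \cite{GV} and T.~Cazenave \cite[Chapter 9]{Caz}. On $\R^d$, this inequality is an equality when $p<(d+2)/(d-2)$. For the critical power and $d=3,4$, X.~Chen, J.~Holmer and S.~Shen \cite{CHS} have recently shown that all finite energy solutions conserve the energy. Whether this remains true for $p>(d+2)/(d-2)$ is a question which goes back to the construction of these solutions. Our first result answers it in the negative for large $p$.

\begin{theo}\label{thm1}
There exists $p_0=p_0(d)$ such that the following holds for every odd $p\geq p_0$.
\begin{enumerate}
\item[i)] Let $M^d=\T^d$, $\omega\in\{-1,1\}$, and let $e:[0,T]\to(0,+\infty)$ be continuous. There is a strong solution of \eqref{nls} such that
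\[
H(u(t))=e(t)\quad\text{for all }t\in[0,T].
\]
\item[ii)] Let $M^d=\R^d$ or $\T^d$, and $\omega=1$. Let $f\in H^\infty(M^d)\setminus\{0\}$, $E>H(f)$ and $\delta>0$. There are $t_*\in(0,\delta)$ and a strong solution on $[0,t_*]$ such that $\sup_t\|u(t)-f\|_{L^2}<\delta$ and
\[
H(u(0))=E,\qquad H(u(t))<E\ \text{ for }0<t\leq t_*,\qquad u(t_*)=f.
\]
\end{enumerate}
\end{theo}

In particular, the energy of a strong solution can be strictly decreasing.

\subsection{Flexibility in the energy space}

L.~Thomann \cite{Th} proved that, for supercritical odd $p$, two solutions which are initially close in $X$ can separate in an arbitrarily short time. His work follows those of G.~Lebeau \cite{Le} on the wave equation and R.~Carles \cite{Ca} on the cubic equation. Related losses of regularity are shown in \cite{Th,AC,CG}, and smooth solutions of the defocusing equation are now known to blow up for some supercritical pairs $(d,p)$ \cite{MRRS,BCGS}. These instabilities occur among solutions which conserve the energy. The next statement describes the class of all strong solutions.

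\begin{theo}\label{thm2}
There exists $\nu_0=\nu_0(d)>0$ with the following property. Let $p\geq p_0$ be odd, $\omega\in\{-1,1\}$ and $T>0$. Let $f\in\mathcal C([0,T];L^2(M^d))$ be any path such that
\[
f(0)\in H^\infty(M^d),\qquad \|f(t)\|_{L^2}=\|f(0)\|_{L^2}\quad\text{for all }t.
\]
For every $\delta>0$ there is a solution $u\in\mathcal C([0,T];H^{1+\nu_0}\cap L^{p+1})$ of \eqref{nls} such that
\[
u(0)=f(0),\qquad \sup_{0\leq t\leq T}\|u(t)-f(t)\|_{L^2}<\delta .
\]
\end{theo}

Thus the closure in $\mathcal C([0,T];L^2)$ of the set of strong solutions with a given smooth datum is exactly the set of paths of constant mass issued from this datum. Theorem \ref{thm2} will be deduced from a local result, which says that the nonlinearity can imitate any real potential.

\begin{theo}\label{thm3}
Let $p\geq p_0$ be odd and $\omega\in\{-1,1\}$. Let $V\in\mathcal C_0^\infty((0,T)\times M^d)$ be real, and let $v\in\mathcal C([0,T];H^\infty)$ be a solution of
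\begin{equation}\label{nlsV}
i\partial_tv+\Delta v=\omega|v|^{p-1}v+Vv
\end{equation}
which does not vanish on $\supp V$. For every neighbourhood $\cO$ of $\supp V$ and every $\delta>0$, there is a solution $u\in\mathcal C([0,T];H^{1+\nu_0}\cap L^{p+1})$ of \eqref{nls} such that
\[
u=v\ \text{ outside }\cO,\qquad \sup_t\|u(t)-v(t)\|_{H^{1/2}}<\delta .
\]
\end{theo}

These results are compatible with the weak-strong uniqueness theorem of M.~Struwe \cite{St}, which assumes both a smooth datum and the energy inequality. They have two limitations. The exponent $p_0$ is very large and we do not compute it, so the range $(d+2)/(d-2)<p<p_0$ is left open. Also, we do not claim that our solutions are limits of the usual approximation schemes.

Our method is convex integration, in the line of J.~Nash \cite{Na}, C.~De Lellis and L.~Sz\'ekelyhidi \cite{DS}, and T.~Buckmaster and V.~Vicol \cite{BV}. For dispersive equations, constructions of this kind were initiated by M.~Christ \cite{Ch} and developed in \cite{GMPR,Pe,QZ}. They produce solutions of low regularity, for which the nonlinear term often has to be given a generalized meaning. To our knowledge, none of them reaches the energy space for \eqref{nls}.

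In the energy space the mass is conserved, and the scheme has to respect this. We therefore work with solutions of \eqref{nlsV} and make the real potential $V$ tend to zero. The main observation is the following. A train of thin, dense and very fast wave packets changes the phase of the background which it crosses by an amount of order one. But it carries very little mass, so it can be created and absorbed by a potential which is small in $L^1$. A large potential is thus traded for a small one. For large $p$, the amplitude of the packets is only a tiny power of their frequency, and the trade is profitable.

Several tools are borrowed. The packets are justified by lifting the fast variables, as in J.-L.~Joly, G.~M\'etivier and J.~Rauch \cite{JMR}. Weak potentials are first concentrated on small cores, with correctors similar to those of \cite{CM}; see also \cite{MS}. Mass is moved by means of Lie brackets of oscillating gradient fields, an idea from control theory \cite{Liu,BP}, together with an iteration in the spirit of A.~K\"all\'en \cite{Ka}.

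\medskip
\noindent The paper is organized as follows.

\noindent 1. In Section \ref{SMass} we show how to restore the local conservation of mass.

\noindent 2. In Section \ref{SOptics} we construct an Ansatz which reduces the potential in one cell.

\noindent 3. In Section \ref{SAnsatz} we assemble the cells and iterate.

\noindent 4. In Section \ref{SProofs} we prove the theorems, using a linear lemma from the appendix.

\begin{nota}
The small parameter is $h$, and $1/h$ is an integer. A \emph{power} of $h$ or of $1/h$ has a positive integer exponent. We write $a\lesssim b$ or $a=O(b)$ if $|a|$ is at most $b$ times a constant independent of $h$, and $a\sim b$ if $a\lesssim b\lesssim a$. Such constants may depend on $m$. By contrast, \emph{a letter $C$ in the exponent of a power depends only on $d$}. We write $f\in S(a,\Lambda)$ if
\[
|\partial_t^j\nabla_x^kf|\leq c_{j,k}\,a\,\Lambda^{2j+k}\qquad\text{for all }j,k\geq0,
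\]
and we call $f$ \emph{negligible} if $f\in S(h^n,1)$ for all $n$. Statements hold for $h$ small enough, and are uniform: the constants in the conclusions depend only on those in the assumptions. If $B\subset\R^d$ is a cube, $B^r$ is its $r$-neighbourhood for the sup norm.
\end{nota}

\section{The local conservation of mass}\label{SMass}

Set $\cL=i\partial_t+\Delta$, $\cJ[u]=(|u|^2,2\im\bar u\nabla u)$ and $\mu[u]=\dv_{t,x}\cJ[u]$. Where $u\neq0$, put $\rho=|u|^2$, $\bv=2\im(\nabla u/u)$ and $W[u]=\re(\cL u/u)$. Then
\[
\mu[u]=\partial_t\rho+\dv(\rho\bv),\qquad \frac{\cL u}{u}=W[u]+\frac{i\mu[u]}{2\rho}.
\]
So $u$ solves a Schr\"odinger equation with a real potential exactly when $\mu[u]=0$. We will use the identities
\begin{equation}\label{pert}
\frac{\cL(ue^\psi)}{ue^\psi}=\frac{\cL u}{u}+\cL\psi+2\frac{\nabla u}{u}\cdot\nabla\psi+\nabla\psi\cdot\nabla\psi
\end{equation}
and, for a positive function $P$ and a constant $\nu\geq0$,
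\begin{equation}\label{FP}
\mu\big[uP^{(1-i\nu)/2}\big]=P\mu[u]+\rho\big(\partial_tP-\nu\Delta P+(\bv-\nu\nabla\log\rho)\cdot\nabla P\big).
\end{equation}
Recall also that a smooth function of zero integral, supported in a box, is the divergence of a field supported in the same box. The field is obtained by integrating in one variable after the other. No derivative is lost, and the constants are powers of the side lengths. A partition of unity extends this to a connected union of overlapping boxes.

\subsection{Cancellation of a flux}

\begin{lemm}\label{pump}
Let $\Lambda$ be a power of $1/h$ and $0<\eta\leq\Lambda^{-C}$. Let $J=(J_0,J_*)\in S(\eta,\Lambda)$ be a compactly supported real vector field in the variables $(t,x)$. Assume that $u\in S(\Lambda,\Lambda)$ and $|u|\geq1/\Lambda$ in the $1/\Lambda$-neighbourhood of $\supp J$. Then there exist $\psi\in S(\sqrt\eta\Lambda^C,\Lambda^C)$ and a negligible field $J'$, both supported in this neighbourhood, such that
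\[
\mu[ue^\psi]=\mu[u]-\dv_{t,x}J+\dv_{t,x}J'.
\]
Here $x$ varies in $\R^d$ or in a torus with integer period.
\end{lemm}

\begin{proof}
Put $\rho_1=\rho-J_0$. We look for a new density $\rho_1+\dv Y$ and a new velocity $\bv+\nabla\Phi$, that is, $2\psi=\log((\rho_1+\dv Y)/\rho)+i\Phi$. The identity of the lemma then holds with $J'=(0,\mathcal E)$, where
\[
\mathcal E=\partial_tY+\bv\dv Y+\rho_1\nabla\Phi+(\dv Y)\nabla\Phi+J_*-J_0\bv .
\]
Let $\chi_0\in S(1,\Lambda)$ be a cutoff equal to $1$ on $\supp J$ and supported in its $1/(3\Lambda)$-neighbourhood. The weight $\chi=e^{-\Lambda(1-\chi_0)}$ satisfies $\chi^{\pm1}\in S(\chi^{\pm1},\Lambda^2)$. Given a field $F=(F_1,\dots,F_d)$, expand
\begin{equation}\label{kernel}
\sum_{k=1}^dF_k(t,x)\,\chi(t,y)\Big(\frac{\sin2\pi(x_k-y_k)}{2\pi}\Big)^3=\sum_{j=1}^{4d}f_j(t,x)g_j(t,y).
\end{equation}
Here $f_j$ is a component of $F$ times a fixed trigonometric polynomial, and $g_j$ is $\chi$ times such a polynomial. Introduce an angle $\vartheta$. Denote by $\langle\cdot\rangle$ the mean in $\vartheta$, and by $\partial_\vartheta^{-1}f$ the primitive of $f-\langle f\rangle$ with zero mean. Set
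\[
\Phi_F=\sum_{j=1}^{4d}\sqrt{2j}\,(f_j\cos j\vartheta+g_j\sin j\vartheta),\qquad Y_F=-\rho_1\partial_\vartheta^{-1}\nabla\Phi_F .
\]
Then
\begin{equation}\label{bracket}
\langle(\dv Y_F)\nabla\Phi_F\rangle=\sum_j\big(\dv(\rho_1\nabla g_j)\nabla f_j-\dv(\rho_1\nabla f_j)\nabla g_j\big)=12\rho_1\chi F .
\end{equation}
Indeed, \eqref{kernel} vanishes to third order on $x=y$, so only the operator $\rho_1(\Delta_y\nabla_x-\Delta_x\nabla_y)$ contributes, and it maps $(x_k-y_k)^3$ to $12\rho_1e_k$.

We take $\vartheta=\lambda t$, $\Phi=\sqrt{\eta\lambda}\,\Phi_F$ and $Y=\sqrt{\eta/\lambda}\,(Y_F+Z)$, where $\langle Z\rangle=0$. By \eqref{bracket}, $\mathcal E$ vanishes if
\begin{align*}
Z&=-\partial_\vartheta^{-1}\Big(\lambda^{-1}(\partial_t+\bv\dv)(Y_F+Z)+\sqrt{\eta/\lambda}\,\dv(Y_F+Z)\,\nabla\Phi_F\Big),\\
F&=-(12\rho_1\chi)^{-1}\Big(\eta^{-1}(J_*-J_0\bv)+\langle(\dv Z)\nabla\Phi_F\rangle\Big),
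\end{align*}
where $\partial_t$ is now taken at fixed $\vartheta$. Starting from $(0,0)$, we update $Z$ and $F$ alternately by these formulas. Both right-hand sides are polynomial in the unknowns and their derivatives. The first carries a factor $\lambda^{-1/2}$. In the second, $J$ is supported where $\chi=1$, and the last term is a product of two factors with weight $\chi$, so the division by $\chi$ is harmless.

By induction, if $\lambda=\Lambda^C$ with $C$ large, the iterates satisfy $F\in S(\Lambda^6\chi,\Lambda^5)$, and the $n$-th increments of $F$ and $Z$ belong to $S(\Lambda^{7-n}\chi,\Lambda^5)$, together with their $\vartheta$-derivatives. We stop at an index $n(h)$ which tends to infinity slowly enough. Then $\mathcal E$ is negligible. Finally we cut off $Y$ and $\Phi$ in the region where $\chi=e^{-\Lambda}$, which adds a negligible term to $\mathcal E$.
\end{proof}

\subsection{Return to the background}

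The next lemma removes a perturbation which is small in $L^\infty$. Its frequency $\Lambda_1$ may be much larger than the inverse of its size.

\begin{lemm}\label{glue}
Let $h^{-2}\leq\Lambda\leq\Lambda_1$ be powers of $1/h$, let $0<\eta\leq\Lambda^{-C}$, and let $B\subset[0,1]^d$ be a cube. Assume that $\log u\in S(1,\Lambda)$ and that $\mu[u]$ is negligible on $[0,3\Lambda^{-2}]\times B^h$. Let $\psi\in S(\eta,\Lambda_1)$ be defined for $0\leq t\leq\Lambda_1^{-2}$ and vanish for $x\notin B$. Assume that
\[
\mu[ue^\psi]\quad\text{and}\quad\int\big(|ue^\psi|^2-|u|^2\big)dx\quad\text{are negligible.}
\]
Then there is $\psi'$ on $[0,3\Lambda^{-2}]\times B^h$, equal to $\psi$ for $t\leq\Lambda_1^{-2}/4$ and to $0$ near $t=3\Lambda^{-2}$ and near $\partial B^h$, such that $\mu[ue^{\psi'}]$ is negligible, $\psi'\in S(\sqrt\eta\Lambda^C,\Lambda_1+\Lambda^C)$, and
\begin{equation}\label{gluecost}
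\big|W[ue^{\psi'}]-W[u]\big|\lesssim\frac{\eta}{t+\Lambda_1^{-2}}+\sqrt\eta\,\Lambda^C .
\end{equation}
\end{lemm}

\begin{proof}
Cut off $\psi$ in time between $\Lambda_1^{-2}/2$ and $\Lambda_1^{-2}$, call the result $\psi_0$, and set $u_*=ue^{\psi_0}$. By \eqref{pert}, $\mu[u_*]/|u_*|^2$ is the sum of a negligible term and of a function $c\in S(\eta\Lambda_1^2,\Lambda_1)$ supported in $[\Lambda_1^{-2}/4,\Lambda_1^{-2}]\times B$. Let $b$ be the drift in \eqref{FP} for $u_*$ and $\nu=1$, cut off in $B^h\setminus B^{h/2}$. Solve on $\R^d$
\[
\partial_tP-\Delta P+b\cdot\nabla P+cP=0,\qquad P(0)=1.
\]
The maximum principle gives $|P-1|\lesssim\eta$. On a parabolic cylinder whose radius is a small multiple of $(t+\Lambda_1^{-2})^{1/2}$, the rescaled drift is bounded and the rescaled $c$ is $O(\eta)$, with all their derivatives. Hence interior parabolic estimates give
\begin{equation}\label{Pest}
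|\partial_t^j\nabla^k(P-1)|\lesssim\eta\,(t+\Lambda_1^{-2})^{-j-k/2}.
\end{equation}
Outside $B$ we have $c=0$ and $|b|\lesssim\Lambda$. In the half-space beyond a face of $B$, compare $P-1$ with $\exp(c_0\Lambda^2t-\Lambda r)$, where $r$ is the distance to the hyperplane of the face and $c_0$ is large. Since $\Lambda h\geq1/h$, we find that $P-1$ is negligible outside $B^{h/4}$.

Let $\psi''=\psi_0+\frac{1-i}2\chi\log P$, where $\chi$ cuts off in $B^{h/2}\setminus B^{h/4}$ and between the times $\frac32\Lambda^{-2}$ and $2\Lambda^{-2}$. By \eqref{FP} and \eqref{Pest}, up to a negligible term, $\mu[ue^{\psi''}]$ is an element of $S(\eta\Lambda^2,\Lambda)$ supported in $[\frac32\Lambda^{-2},2\Lambda^{-2}]\times B^{h/2}$. Its integral is negligible, by the assumption on the mass. Up to a negligible term it is therefore the divergence of a field in $S(\eta\Lambda^C,\Lambda^C)$ supported in the same box. Lemma \ref{pump} removes this field and gives $\psi'$. The bound \eqref{gluecost} follows from \eqref{pert} and \eqref{Pest}.
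\end{proof}

In the applications, $ue^\psi$ coincides with $u$ outside a cube, and has the same modulus as $u$ at an earlier time. Since both have a negligible $\mu$ in between, the assumption on the mass is automatic.

\section{Nonlinear geometric optics}\label{SOptics}

In this section the equation has been rescaled. The background has modulus close to $1$, and the nonlinearity is $\omega\gamma|u|^{2m}u$, where
\begin{equation}\label{gamma}
h^{3m}\leq\gamma\leq1 .
\end{equation}

\begin{defi}
A pair $(U,W)$ of smooth functions is \emph{admissible} if $W$ is real, $\cL U-WU$ is negligible, and $W=0$ wherever $|U|\leq1/8$. Its \emph{defect} is $W-\omega\gamma|U|^{2m}$.
\end{defi}

When $|u|=1+o(1)$ and $\mu[u]$ is negligible, we identify $u$ with the admissible pair $(u,W[u])$.

\subsection{A phase shift produced by the nonlinearity}

\begin{prop}\label{kick}
Let $\Lambda$ and $1/\delta$ be powers of $1/h$. There is an integer $n$, depending only on $d$ and on the exponents of these powers, such that the following holds for $m\geq n$. Let $B\subset[0,1]^d$ be a cube, and let $u_\pm$ satisfy on $[0,\delta]\times B^{3h}$
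\[
\log u_\pm\in S(1,\Lambda),\quad|u_\pm|=1+O(h),\quad W[u_+]=O(1),\quad\mu[u_\pm]\text{ negligible}.
\]
Assume that $u_+=u_-$ for $x\notin B$, and that $u_+(0)=e^{-i\varphi}u_-(0)$, where $\varphi\in S(1,\Lambda)$ is real, supported in $B$, and $|\varphi|\leq1$. Then there is an admissible pair $(U,W)$, equal to $u_-$ near $t=0$ and to $u_+$ near $t=\delta$ and near $\partial B^{3h}$, such that
\[
U\in S(h^{-2},h^{-n}),\qquad W,\ \gamma|U|^{2m}\in S(h^{-n},h^{-n}),
\]
\[
\big\|(W-\omega\gamma|U|^{2m})(t)\big\|_{L^1}\lesssim\mm_0(t),\qquad\int_0^\delta\mm_0\,dt\lesssim\delta .
\]
The function $\mm_0$ does not depend on $u_\pm$, $\varphi$ or $\gamma$.
\end{prop}

\begin{proof}
Increase $\Lambda$ so that $\Lambda\geq h^{-2}$ and $4\Lambda^{-2}\leq\delta$. Choose a power $\eta$ of $h$ with $\sqrt\eta\Lambda^C\leq\delta$, where $C$ comes from Lemma \ref{glue}, and put $\ell=h^4\eta$. A much smaller power $\eps$ of $h$ will be fixed in Step 3.

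\medskip\noindent\emph{Step 1. The profile equations.} We use the variables
\begin{equation}\label{fast}
s=\eps^{-5}t,\qquad y=\eps^{-2}(x_1-2\eps^{-4}t),\qquad\theta=\eps^{-4}x_1-\eps^{-8}t,
\end{equation}
with $0\leq s\leq6$ and $y,\theta\in\R/2\pi\Z$. On functions of $(s,x,y,\theta)$, the operator $\eps^5\cL$ becomes
\[
\mathbf L=i\partial_s+\eps^{-3}\cA_3+\eps^{-1}\cA_1+\eps\big(\partial_y^2+2\partial_{x_1}\partial_\theta+2\eps^2\partial_{x_1}\partial_y+\eps^4\Delta_x\big),
\]
where $\cA_3=\partial_\theta^2-i\partial_\theta$ and $\cA_1=2(\partial_\theta-i)\partial_y$. Both $\cA_3$ and $\cA_1$ annihilate the profiles
\[
\cU=w_0(s,x)+w_1(s,x,y)e^{i\theta}.
\]
For a real potential $\bW(s,x,y,\theta)$, the profile equations are
\begin{equation}\label{profile}
i\partial_sw_0=\langle\bW\cU\rangle_{y,\theta},\qquad i\partial_sw_1=\langle\bW\cU e^{-i\theta}\rangle_\theta,
\end{equation}
where the brackets denote means. We use two kinds of potentials, each with a time profile $\beta_k(s)\geq0$ of integral one.

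A \emph{pulse} $\xi(x,y)$ is the potential $2\beta_k(s)\re(\xi e^{i\theta})$. For it, \eqref{profile} reads $i\partial_sw_0=\beta_k\langle\bar\xi w_1\rangle_y$, $i\partial_sw_1=\beta_k\xi w_0$. With $\|\xi\|^2=\langle|\xi|^2\rangle_y$, the pulse maps $(w_0,w_1)=(1,0)$ to
\[
\Big(\cos\|\xi\|,\ -i\,\frac{\sin\|\xi\|}{\|\xi\|}\,\xi\Big).
\]
The pulse $-\xi$ undoes the pulse $\xi$.

The second kind is a multiple of $|\cU|^{2m}$. With
\[
\Omega(r_0,r_1)=\sum_{j=0}^m\binom{m+1}{j}\binom mj r_0^{2m-2j}r_1^{2j},
\]
we have $\langle|\cU|^{2m}\cU\rangle_\theta=\Omega(|w_0|,|w_1|)w_0$ and $\langle|\cU|^{2m}\cU e^{-i\theta}\rangle_\theta=\Omega(|w_1|,|w_0|)w_1$. Such a potential only rotates the phases of $w_0$ and $w_1$.

\medskip\noindent\emph{Step 2. Construction of the profile.} Fix a nonzero $\beta\in\mathcal C_0^\infty((-1,1))$ with $0\leq\beta\leq1$, and define $A>0$ by
\[
\eps^5\gamma\,\ell\,\mathcal H(A)=1,\qquad\mathcal H(A)=\frac1{2\pi}\int_\R\big(\Omega(1,A\beta(y))-1\big)dy .
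\]
Then $\eps^5\gamma A^{2m}\sim1/\ell$. By \eqref{gamma}, we have $1\leq A\leq h^{-2}$ when $m$ is large compared with the exponent of $\eps^5\ell$. Put
\[
g(x)=\eps^5\gamma|u_-(0,x)|^{2m},\qquad\ell_1(x)=\ell\,(2\pi+\omega\varphi(x))\,|u_-(0,x)|^{-2m}.
\]
Choose cutoffs $\chi_1,\chi_2,\chi\in S(1,1/\eta)$ in the variable $x$, with values in $[0,1]$, such that
\begin{itemize}
\item $\chi_1=1$ on $B$, and $\supp\chi_1\subset B^\eta$;
\item $\chi_2=1$ on $B^\eta\setminus B$, and $\supp\chi_2\subset B^{2\eta}$ has measure $O(\eta)$;
\item $\chi=1$ on $B^{2\eta}$, and $\supp\chi\subset B^h$.
\end{itemize}
The time profiles $\beta_1,\dots,\beta_5$ are supported in
\[
[1,1+\eta],\quad[1+\eta,2+\eta],\quad[2+\eta,2+2\eta],\quad[3,4],\quad[4,5].
\]
We take $\beta_1,\beta_3\in S(1/\eta,1/\eta)$, the others in $S(1,1/\eta)$, and $\beta_2=1$ on $[1+2\eta,2]$. Starting from $(w_0,w_1)=(1,0)$, we apply a potential $\bW^0$ made of five stages.

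\emph{Stage 1} is the pulse $\xi_1=A\chi_1(x)\beta(y/\ell_1(x))$, where $|y|\leq\pi$. Since $\|\xi_1\|^2\lesssim A^2\ell\leq\eta$, it leads to $|w_0|=1+O(\eta)$ and $|w_1|=(1+O(\eta))\xi_1$.

\emph{Stage 2} is $\omega\beta_2\chi g|\cU|^{2m}$. It multiplies $w_0$ by $e^{-i\Theta_0(x)}$ and $w_1$ by $e^{-i\Theta_1(x,y)}$, where $\Theta_1=O(1/\ell)$ and
\[
\Theta_0=\omega\chi g\,\langle\Omega(|w_0|,|w_1|)\rangle_y=(2\pi\omega+\varphi)\frac{\mathcal H(A\chi_1)}{\mathcal H(A)}+O(\eta).
\]
Hence $e^{-i\Theta_0}=e^{-i\varphi}+O(\eta)$, except in the layer $B^\eta\setminus B$.

\emph{Stage 3} is the pulse $-\xi_1e^{i(\Theta_0-\Theta_1)}$. It leads exactly to $(e^{-i\Theta_0},0)$.

\emph{Stages 4 and 5} are the pulses $\frac\pi2\chi_2$ and $-\frac\pi2\chi_2e^{i(\varphi-\Theta_0)}$. Where $\chi_2=1$, they map $(e^{-i\Theta_0},0)$ to $(0,-ie^{-i\Theta_0})$ and then to $(e^{-i\varphi},0)$. Elsewhere they undo each other up to $O(\eta)$. Therefore, for all $x$,
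\begin{equation}\label{final}
\cU=e^{-i\varphi}+O(\eta)\qquad\text{for }s\geq5 .
\end{equation}

We next make the potential vanish near the zeros of $\cU$. Let $0\leq\varkappa\leq1$ be a smooth function of $|\cU|$, equal to $0$ for $|\cU|\leq1/4$ and to $1$ for $|\cU|\geq1/2$. At all times $|w_0|^2+|w_1|^2\geq1/2$, so $\varkappa=1$ on half of the circle in $\theta$. The Gram matrix of $(1,\cos\theta,\sin\theta)$ for the weight $\varkappa$ is thus uniformly positive. Hence there is a unique real combination $\Pi$ of these three functions such that
\[
\bW=\varkappa\,(\bW^0+\Pi)
\]
has the same Fourier coefficients of orders $0,\pm1$ in $\theta$ as $\bW^0$. Only these coefficients enter \eqref{profile}, so $\cU$ solves \eqref{profile} for $\bW$. Moreover
\begin{equation}\label{WW0}
|\bW-\bW^0|\lesssim\sup_\theta\,(1-\varkappa)|\bW^0| .
\end{equation}

\medskip\noindent\emph{Step 3. From the profile to an admissible pair.} Since $A\leq h^{-2}$ and $gA^{2m}\lesssim1/\ell$, we have $\cU\in S(h^{-2},\Lambda_2)$ and $\bW\in S(\Lambda_2,\Lambda_2)$ in the variables $(s;x,y,\theta)$, with $\Lambda_2=\ell^{-C}$. It is essential that $\Lambda_2$ depends neither on $\eps$ nor on $m$. We fix $\eps$ so that $\eps\Lambda_2^C\leq\eta\ell$ for the finitely many exponents $C$ below.

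By \eqref{profile}, $\bW\cU-i\partial_s\cU=F_1+F_3$, where $F_1$ is independent of $\theta$ and has zero mean in $y$, and $F_3$ has no Fourier mode of order $0$ or $1$ in $\theta$. We can therefore set
\[
\mathbf U=u_-\,\big(\cU+\eps\cA_1^{-1}F_1+\eps^3\cA_3^{-1}F_3\big),
\]
and $\cA_3\cA_1^{-1}F_1=0$. Let $\widetilde W$ be $W[u_-]$ cut off in $B^{3h}\setminus B^{2h}$. Let $\beta_0(s)$ be equal to $0$ for $s\leq1/2$ and to $1$ for $s\geq1$, and put $\bW_1=\bW+\eps^5(1-\beta_0\chi)\widetilde W$. For $x\in B^{2h}$, up to a negligible term, $(\mathbf L-\bW_1)\mathbf U$ is a function $\mathbf r\in S(\eps\Lambda_2^C,\Lambda_2)$ supported in $\{s\geq1/2,\ x\in B^h\}$.

Solve $(\mathbf L-\bW_1)\mathbf Z=-\mathbf r$, $\mathbf Z(0)=0$, for $x\in\R^d$ and periodic $y,\theta$. The operator $\mathbf L-i\partial_s$ is symmetric with constant coefficients, and $\bW_1$ is real. Induction on $k$ in the energy estimate gives $\|\mathbf Z\|_{H^k}\lesssim\eps\Lambda_2^{C+2k}$. Substitute \eqref{fast}. By the Sobolev embedding and the equation, $\mathbf Z$ becomes a function
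\[
z\in S(\eps\Lambda_2^C,\Lambda_3),\qquad\Lambda_3=\eps^{-4}\Lambda_2^C .
\]
Outside $B^h$ it solves $\cL z=\widetilde Wz$. Let $\|f\|_k=\sup_t\sum_{j\leq k}\Lambda_3^{-j}\|\nabla^jf\|_{L^2}$. Let $\chi',\chi''\in S(1,1/h)$ be cutoffs supported in $B^{3h}\setminus B^h$, with $\chi''=1$ on $\supp\chi'$. The time interval has length $6\eps^5$, so the energy estimate gives
\[
\|\chi'z\|_k\lesssim\eps^5\Lambda_3h^{-1}\|\chi''z\|_{k+1}\leq h\|\chi''z\|_{k+1}.
\]
By iteration, $z$ is negligible in $B^{2h}\setminus B^{3h/2}$, and we cut it off there.

For $0\leq t\leq6\eps^5$, define $U=\mathbf U+z$ and $W=\eps^{-5}\bW+(1-\beta_0\chi)W[u_-]$. Then $\cL U-WU$ is negligible, and
\begin{equation}\label{Uapprox}
U=u_-(0,x)\,\cU+O(\eta\ell).
\end{equation}
If $|U|\leq1/8$, then $|\cU|\leq1/4$, which forces $\varkappa=0$ and $\beta_0\chi=1$. So the pair is admissible. By \eqref{final}, $U=u_+(1+O(\eta))$ for $s\geq5$. Lemma \ref{glue}, started at $t=5\eps^5$ with the cube $B^{2h}$ and a large enough power $\Lambda_1$, leads from $U$ to $u_+$ before time $\delta$. On the overlap, $W$ and $W[U]$ differ by a negligible term, and we patch them by a cutoff in time. The symbol estimates of the statement follow from the construction.

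\medskip\noindent\emph{Step 4. The defect.} For $s\leq5$, \eqref{Uapprox} gives
\[
\eps^5(W-\omega\gamma|U|^{2m})=\bW-\omega g|\cU|^{2m}+O(\eta).
\]
We estimate the norm of the right-hand side in $L^1_x$, using \eqref{WW0}.
\begin{itemize}
\item For $s\in[1+2\eta,2]$, the two main terms cancel up to $O(\eps^5)$, and the norm is $O(\eta)$.
\item For the other $s\in[1,2+2\eta]$, which form a set of length $O(\eta)$, the norm is $O(1)$. Indeed both terms are $O(1/\ell)$ on the set $\{|y|\leq\ell_1\}$, of measure $O(\ell)$, and $O(\eps^5)$ elsewhere.
\item For $s\notin[1,2+2\eta]$, we have $g|\cU|^{2m}=O(\eps^5)$, while $\bW$ is bounded and supported in $\supp\chi_2$. The norm is $O(\eta)$.
\end{itemize}
These bounds contribute $O(\eta)$ to the integral in $t$. For $s\geq5$ we use \eqref{gluecost} and $W[u_+]=O(1)$, which contribute $O(\delta+\eta\log(1/h))=O(\delta)$. None of these majorants depends on the data.
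\end{proof}

\subsection{The Ansatz in one cell}

Let $Q=[0,1]^{1+d}$ and $Q_j=[jh,1-jh]^{1+d}$. Given integers $n_0,n_2\geq1$, set
\begin{equation}\label{DG}
D=h^{n_2},\qquad\kappa=h^{n_0}D^2,\qquad G=(D\kappa)^{-1}.
\end{equation}

\begin{prop}\label{cell}
Let $n_2$ be large in terms of $d$ and $n_0$, let $m$ be large in terms of $d$ and $n_0$, and let $0<q<1$. Assume that, on $[0,1]\times[-1,2]^d$,
\[
\log u\in S(h^3,1),\qquad\mu[u]=0,\qquad V:=W[u]-\omega\gamma|u|^{2m}\in S(a,1),
\]
where $a\lesssim1$ is bounded below by some fixed power of $h$. Then there is an admissible pair $(U,W)$ on $Q$, equal to $u$ outside $Q_3$, with defect $V'$, such that
\begin{equation}\label{cell1}
U\in S(h^{-2},G),\qquad W,\ \gamma|U|^{2m}\in S(G^2,G),\qquad U-u,\ V'\in S(aG^3,G),
\end{equation}
\begin{equation}\label{cell2}
\int_{[0,1]^d}|V'(t,x)|^qdx\lesssim a^q\,\mm(t),\qquad\int_0^1\mm\,dt\lesssim\kappa^{3(1-q)}+h^q .
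\end{equation}
The function $\mm$ is at most $G^3$ and does not depend on $u$, $a$ or $\gamma$.
\end{prop}

\begin{proof}
Let $\chi\in S(1,1/h)$ be a cutoff supported in $Q_9$ and equal to $1$ on $Q_{10}$. Let $B=[8h,1-8h]^d$. We leave the part $(1-\chi)V$ untouched. It contributes $O(h)$ to $\int\mm$.

\medskip\noindent\emph{Case 1: $a>h^{n_0+4}$.} We replace $\chi V$ by a series of phase shifts. Put $\delta_0=h^{n_0+5}$. Let $\tau$ be a large power of $h$, let $t_j=j\tau$, and set
\[
\sigma(t,x)=\int_{t_j}^t\chi V\,dt'\qquad\text{for }t_j\leq t<t_{j+1}.
\]
Then $\mu[ue^{i\sigma}]=2\dv(\rho\nabla\sigma)$. Let $P$ be the continuous solution of
\[
\partial_tP+(\bv+2\nabla\sigma)\cdot\nabla P+2\rho^{-1}\dv(\rho\nabla\sigma)P=0,\qquad P(0)=1.
\]
By the method of characteristics, $P-1$ is supported in $B$ and $\nabla^k(P-1)=O(\tau h^{-2-k})$. By \eqref{FP} with $\nu=0$, the function $u_*=ue^{i\sigma}\sqrt P$ satisfies $\mu[u_*]=0$ on each interval $(t_j,t_{j+1})$. By \eqref{pert}, its defect there is $(1-\chi)V+O(\tau h^{-4})$.

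For $t\geq1-8h$ we have $\sigma=0$ and $P-1\in S(\tau h^{-2},h^{-2})$. At this time we return to $u$ by Lemma \ref{glue}, with $\Lambda=\Lambda_1=h^{-2}$. We fix $\tau$ so that all the errors so far are $O(\delta_0)$.

At each $t_j\leq1-9h$, the function $u_*$ jumps by the factor $e^{-i\sigma(t_j^-)}$. Let $u_+$ be its branch after $t_j$, and let $u_-$ be the previous branch, continued past $t_j$ by the same formulas. We remove the jump by Proposition \ref{kick}, with $\Lambda=h^{-2}$ and $\delta=\tau\delta_0$. There are at most $1/\tau$ jumps, so
\[
\|(V'-(1-\chi)V)(t)\|_{L^1}\lesssim\mm_1(t),\qquad\int_0^1\mm_1\,dt\lesssim\delta_0 .
\]
By H\"older's inequality, this contributes to $\mm$ the term $(h^{-n_0-4}\mm_1)^q$, whose integral is $O(h^q)$. The exponents used in this case depend only on $d$ and $n_0$. Hence \eqref{cell1} holds for large $n_2$.

\medskip\noindent\emph{Case 2: $a\leq h^{n_0+4}$.} We concentrate $\chi V$ on small cores. Let $g_\kappa\geq0$ be a standard bump of radius $\kappa$ and integral one on $\T^3$, and let $Z$ solve $\Delta Z=g_\kappa-1$, $\int Z=0$. Then $|\nabla^kZ(y)|\lesssim(\kappa+|y|)^{-1-k}$, where $|y|$ is the distance to $\Z^3$. With $x'=(x_1,x_2,x_3)$, set
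\[
\zeta=D^2\chi V\,Z(x'/D),\qquad\ww=(\kappa+|x'/D|)^{-2},\qquad a'=aD^2/\kappa\leq h^4 .
\]
Then $\zeta\in S(a',G)$ and $|\nabla_{t,x}\zeta|\lesssim aD\ww$. On the unit cube, $\int\ww\lesssim1$ and $\int\ww^2\lesssim1/\kappa$.

We take $U=ue^\zeta(1+R)^{(1-i\nu)/2}$ with $\nu=h^3$. By \eqref{FP}, $\mu[U]=0$ if
\begin{equation}\label{eqR}
\partial_tR-\nu\Delta R+b\cdot\nabla R=-c+\mathcal N,\qquad R(0)=0,
\end{equation}
where
\[
b=\bv-\nu\nabla\log\rho,\qquad c=2(\partial_t+\bv\cdot\nabla)\zeta,\qquad\mathcal N=2\nu\nabla\zeta\cdot\nabla R-cR .
\]
We cut off $b\in S(h^3,1)$ in $[-1,2]^d\setminus[0,1]^d$ and solve \eqref{eqR} on $\R^d$.

\emph{Uniform bounds.} We have $e^{r^2\Delta}\ww\lesssim1+(\kappa+r/D)^{-2}$, and the integral of the right-hand side over $0<r<1$ is $O(D/\kappa)$. Write $\|R\|=\sup_t\|R\|_{W^{1,\infty}}$. Duhamel's formula for the heat equation, with $r^2=\nu(t-t')$, gives
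\[
\|R\|\lesssim\nu^{-1}a'(1+\|R\|)+h^{3/2}\|R\|,\qquad\text{hence}\quad\|R\|\lesssim\nu^{-1}a'\leq h .
\]
Interior estimates on cylinders of radius $1/G$ and duration $1/(\nu G^2)$ then give $R\in S(\nu^{-1}a',G)$. The right-hand side of \eqref{eqR} is supported in $Q_9$. As in Lemma \ref{glue}, the barrier $\exp(c_0t-r/\sqrt\nu)$ shows that $R$ is negligible at distance at least $h/2$ from $[9h,1-9h]^d$. In the definition of $U$ we can thus cut off $R$ so that it is supported in $B$.

\emph{Bounds in $L^1$.} Uniformly in $t$, we have $\|c\|_{L^1}\lesssim aD$ and $\|\mathcal N\|_{L^1}\lesssim\nu^{-1}a'aD$. Duhamel's formula gives $\|R\|_{W^{1,1}}\lesssim\nu^{-1/2}aD$. For the second derivatives, we use $\|\nabla^2e^{\nu t\Delta}\|_{L^1\to L^1}\lesssim1/(\nu t)$ when $t$ exceeds a large power of $h$. For smaller $t$ we put one derivative on the source, which is bounded by $aG^C$ and has compact support. The loss is logarithmic, and we obtain
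\[
\|R\|_{W^{2,1}}+\|\partial_tR\|_{L^1}\lesssim h^{-4}aD .
\]
Moreover $\Delta\zeta=\chi V(g_\kappa(x'/D)-1)+O(h^{-1}aD\ww)$ and $\|\nabla\zeta\|_{L^2}^2\lesssim aa'$. By \eqref{pert}, uniformly in $t$,
\begin{equation}\label{Vconc}
\big\|V'-(1-\chi)V-\chi V\,g_\kappa(x'/D)\big\|_{L^1}\lesssim ha .
\end{equation}

\emph{Return to $u$.} For $t\geq1-8h$, the source in \eqref{eqR} has been zero for a time at least $h$. Over such a time, the propagator of the left-hand side maps $H^{-k}$ to $H^l$ with norm $O(h^{-2(k+l)})$, since $b/\nu\in S(1,1)$ and $\nu h=h^4$. Now $c$ is a sum of products of a function in $S(1,1/h)$ with one of the mean-zero functions $Z$, $\nabla Z$, evaluated at $x'/D$. Hence $\|c\|_{H^{-k}}\lesssim(D/h)^k$ for all even $k\geq2$, and the contribution of $c$ is negligible. For $\mathcal N$ we use $L^1\subset H^{-d}$. We conclude that, for $t\geq1-8h$,
\[
R\in S(\eta,h^{-2}),\qquad\eta=h^{-C-n_0}a^2D .
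\]
This bound is quadratic in $a$. If $n_2$ is large, Lemma \ref{glue} with $\Lambda=\Lambda_1=h^{-2}$ therefore leads back to $u$ with a perturbation and an additional defect of size $O(ha)$. So \eqref{Vconc} persists, and \eqref{cell1} holds. Since $\int g_\kappa^q\lesssim\kappa^{3(1-q)}$, we get \eqref{cell2}.

Finally we add the majorants of the two cases. By \eqref{cell1}, the sum may be truncated at the level $G^3$.
\end{proof}

\section{Validity of the Ansatz}\label{SAnsatz}

We fix the exponents in the following order, all in terms of $d$. The integer $n_1\geq3$ is given by Step 2 below, and depends only on the exponent $C$ of Lemma \ref{pump}. We put $n_0=2n_1+9$, choose $n_2$ large as in Proposition \ref{cell}, and define $n_3$ by $h^{-n_3}=h^{-n_1-4}G$. By \eqref{DG},
\begin{equation}\label{gain}
\kappa^3=h^{2n_3+1}.
\end{equation}
Then we set
\[
q=1-\frac1{100n_3},\qquad\alpha=\frac{1-q}{2n_3},
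\]
choose a large integer $L\geq100n_3/\alpha$, and put $N=100L$. Last, we take $m$ large in terms of $N$. This defines $p_0$.

To $h$ we attach the frequency $K=h^{-L}$. The \emph{$K$-variables} are $(K^2t,Kx)$. Fix an open set $\cO\Subset(0,T)\times M^d$.

\begin{defi}\label{sub}
Let $\Gamma\geq1$. A smooth function $u$ on $[0,T]\times M^d$ is an \emph{$(h,\Gamma)$-subsolution}, with compact defect set $\Sigma\subset\cO$, if the following holds.
\begin{enumerate}
\item[a)] $u$ solves \eqref{nls} outside $\Sigma$, and $|u|\geq h$ on $\Sigma$.
\item[b)] $|u|^{2m}\leq K^2$. In the $K$-variables, the derivatives of $u$ of orders $1$ to $N$ are bounded by $1$.
\item[c)] In the $K$-variables, $\mu[u]=\dv_{t,x}J$, where $J$ is smooth and supported in $\Sigma$, $|J|\leq K^{-10}$, and the derivatives of $J$ of order at most $N-2$ are bounded by $1$.
\item[d)] The function $\cV[u]=\cL u/u-\omega|u|^{2m}$, extended by $0$ outside $\Sigma$, satisfies
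\[
\sup_t\int_{M^d}|\cV[u]|^qdx\leq\Gamma K^{-2(1-q)-\alpha}.
\]
\end{enumerate}
\end{defi}

Note that $|u|\leq1/h$, since $m\geq L$. Define $h'$ by $1/h'=\lceil h^{-1-n_3/L}\rceil$. The corresponding frequency is $K'\sim Kh^{-n_3}$.

\begin{prop}\label{step}
Let $h$ be small, independently of $\Gamma$. Let $u$ be an $(h,\Gamma)$-subsolution, and assume that the $h$-neighbourhood of $\Sigma$ lies in $\cO$. Then there is an $(h',\Gamma)$-subsolution $u'$ such that $\supp(u'-u)$ and the defect set of $u'$ lie in this neighbourhood, and, for all $t$ and $0\leq s\leq2$,
\begin{equation}\label{increment}
\|u'-u\|_{H^s}^2\leq\Gamma K^{2s-2-\alpha/2},\qquad\|u'-u\|_{L^{p+1}}^{p+1}\leq\Gamma K^{-\alpha/2}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Improving the conservation of mass.} We work in the $K$-variables. Let $\tilde u$ and $\tilde J$ be the convolutions of $u$ and $J$, at scale $h^3$, with a smooth compactly supported kernel of integral one whose moments of orders $1$ to $N$ vanish. Then
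\[
\tilde u\in S(h^{-1},h^{-3}),\qquad\tilde J\in S(K^{-10},h^{-3}),\qquad\|u-\tilde u\|_{\mathcal C^1}+\|J-\tilde J\|_{L^\infty}\lesssim h^{2N}.
\]
In the $h^2$-neighbourhood of $\Sigma$ we have $|u|,|\tilde u|\geq2h/3$. Lemma \ref{pump}, applied to $\tilde u$ and $\tilde J$ with $\Lambda=h^{-3}$, gives $\psi\in S(K^{-5}h^{-C},h^{-C})$ and a negligible $J'$. Set $u_1=ue^\psi$. Then $\mu[u_1]=\dv_{t,x}J_1$, with
\[
J_1=J-\tilde J+J'+\big(\cJ[ue^\psi]-\cJ[u]\big)-\big(\cJ[\tilde ue^\psi]-\cJ[\tilde u]\big)=O(h^N).
\]
Both $\psi$ and $J_1$ are supported in the closed $h^2/2$-neighbourhood $\Sigma_1$ of $\Sigma$. In the $h^2$-neighbourhood we have $|u_1|\geq h/2$. There, the derivatives of order $k\geq1$ of $\log u_1$ (for $k\leq N$) and of $J_1$ (for $k\leq N-2$) are $O(h^{-Ck})$. In the original variables, \eqref{pert} gives
\begin{equation}\label{u1}
|\cV[u_1]-\cV[u]|\leq K^{-1},\qquad\|u_1-u\|_{H^s}\lesssim K^{s-4}\quad(0\leq s\leq2).
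\end{equation}

\medskip\noindent\emph{Step 2. The cells.} Let $n_1=C+3$, with the last exponent $C$, and $\lambda=h^{n_1}/K$. Divide $M^d$ into cubes of side $\lambda$. Cut the column above the $j$-th cube into cells, at the times $\lambda^2(\theta_j+\Z)$. The shifts $\theta_j\in[0,1)$ will be chosen in Step 4.

Consider a cell which meets $\Sigma_1$, and rescale it parabolically to $Q$. Let $u_Q$ be the value of $u_1$ at its centre. Then $\gamma=\lambda^2|u_Q|^{2m}$ satisfies \eqref{gamma}. On $[-3,4]^{1+d}$, the derivatives of order $k$ considered in Step 1 are now $O(h^{3k})$.

Let $\Psi$ be the Taylor polynomial of degree $N-1$ of $\log(u_1/u_Q)$. The function $\mu[e^\Psi]$ is $O(h^{N-2})$ in $W^{-1,\infty}$ and bounded in every $\mathcal C^k$. By interpolation it belongs to $S(h^{N/2},1)$. Solving the transport equation given by \eqref{FP} with $\nu=0$, we find $P$ such that $P-1\in S(h^{N/2},1)$ and $\hat u=e^\Psi\sqrt P$ satisfies $\mu[\hat u]=0$. With $V=W[\hat u]-\omega\gamma|\hat u|^{2m}$, we have
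\begin{equation}\label{hat}
\log\hat u\in S(h^3,1),\qquad\|u_1/u_Q-\hat u\|_{\mathcal C^3}\lesssim h^{N/2},\qquad\lambda^2\cV[u_1]=V+O(h^{N/2}).
\end{equation}
By Taylor's formula, $V$ differs from a polynomial of degree $N$ by an element of $S(h^{N/2},1)$. On these polynomials every norm is equivalent to the quasi-norm of $L^q(Q)$. Hence
\[
V\in S(a_Q+h^{N/2},1),\qquad a_Q:=\|\lambda^2\cV[u_1]\|_{L^q(Q)}\lesssim1 .
\]
We call the cell \emph{active} if $a_Q\geq K^{-4}$. On all other cells we have $|\cV[u_1]|\leq K^{-1}$, and we set $u'=u_1$.

\medskip\noindent\emph{Step 3. An active cell.} Proposition \ref{cell}, applied to $\hat u$ with $a=a_Q$, gives a pair $(U,W)$ with defect $V'$. We correct it so that \eqref{nls} holds exactly near its zeros. Let $\chi_0$ be a cutoff equal to $1$ on $[0,1/20]$ and to $0$ on $[1/10,+\infty)$, and put
\[
F(w)=\omega\gamma|w|^{2m}w\,\chi_0(|u_Qw|/h),\qquad w\in\mathbb C .
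\]
The derivatives of $F$ of order $k$ are $O(h^{2m-2k})$. Let $\chi_1,\chi_2\in S(1,1/h)$ be cutoffs, with $\chi_j=1$ on $Q_j$ and $\supp\chi_j\subset Q_{j-1}$. Solve on $[0,1]\times\R^d$
\[
\cL z=\chi_1\big(Wz+F(U+z)-(\cL U-WU)\big),\qquad z(0)=0 .
\]
As $W$ is real, the linear propagator with potential $\chi_1W$ has norm $O(G^{Ck})$ on $H^k$. If $m$ is large in terms of $N$, the contraction principle in $\mathcal C([0,1];H^{2N+d})$ gives a smooth solution with $\|z\|_{\mathcal C^N}\lesssim h^N$. On $Q$ we define
\[
u'=(1-\chi_2)u_1+\chi_2\,u_Q\,(U+z).
\]
On $Q_2$ we have $\cL(U+z)=W(U+z)+F(U+z)$, so that $\mu[u']=0$ there. On $Q\setminus Q_3$ we have $U=\hat u$ and $|u'|\geq h/4$. At a point of $Q$ where $|u'|<h/20$, we have $|U|\leq1/8$, hence $W=0$ and $\chi_0=1$, and $u'$ solves \eqref{nls}. Moreover, by \eqref{hat},
\begin{equation}\label{newV}
\lambda^2\cV[u']=V'+O(h^{N/3})\qquad\text{on }Q .
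\end{equation}

Let $\Sigma'$ be the set of points of $\Sigma_1$ and of the active cells where $|u'|\geq h/20$. Then a) holds for $u'$. The passage from the variables of a cell to the $K'$-variables is a dilation by $\lambda K'\sim h^{-4}G$, so b) follows from \eqref{cell1}.

For c), consider on an active cell the function
\[
\mu[u']-\dv_{t,x}\big((1-\chi_2)J_1\big)=\mu[u']-(1-\chi_2)\mu[u_1]+\nabla_{t,x}\chi_2\cdot J_1 .
\]
It has zero integral and is supported in the closure of $Q_1\setminus Q_2$. It is $O(h^{N/3})$, and its derivatives of order $k\leq N-2$ are $O(h^{-C(k+1)})$. The shell $Q\setminus Q_3$ is connected. So this function is the divergence of a field $J_Q$ supported in the interior of the shell, with the same bounds up to a factor $h^{-C}$. We replace $J_1$ by $(1-\chi_2)J_1+J_Q$ on each active cell. The exponents $C$ here do not involve $n_2$, which is large, and $N=100L$. Hence c) holds in the $K'$-variables.

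\medskip\noindent\emph{Step 4. Choice of the shifts.} The majorant $\mm$ is small only on average, so the cells must not act simultaneously. Fix $t$. Let $b_j$ be the integral of $|\lambda^2\cV[u_1]|^q$, in the variables of the cells, over the part $|t'-t|\leq\lambda^2$ of the $j$-th column. It does not depend on the shifts, and it bounds $a_Q^q$ for the cell of this column which contains the time $t$. We have $b_j\lesssim1$ and, by d) and \eqref{u1},
\begin{equation}\label{sumb}
\lambda^{d-2q}\sum_jb_j\lesssim\Gamma K^{-2(1-q)-\alpha}.
\end{equation}
Extend $\mm$ periodically. By \eqref{cell2} and \eqref{newV},
\[
\int|\cV[u'](t)|^qdx\lesssim K^{-q}+\lambda^{d-2q}\sum_jX_j,\qquad X_j=b_j\,\mm(\lambda^{-2}t-\theta_j).
\]
Take the $\theta_j$ independent and uniformly distributed. Then $0\leq X_j\leq G^4$ and $\mathbb EX_j\lesssim\kappa^{3(1-q)}b_j$, since $h^q\leq\kappa^{3(1-q)}$. From $e^x\leq1+2x$ on $[0,1]$ and Markov's inequality,
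\[
\mathbb P\Big(\sum_jX_j\geq2\sum_j\mathbb EX_j+G^4/h\Big)\leq e^{-1/h}.
\]
We can therefore choose the shifts so that this event fails for all $t\in K^{-20}\Z\cap[0,T]$. By a) and b), $|\partial_t\cV[u']|\leq K^{10}$, which takes care of the other times. As $d\geq3$, we have $\lambda^{d-2q}G^4/h\leq K^{-1/2}$. With \eqref{gain} and \eqref{sumb} we obtain
\begin{align*}
\sup_t\int|\cV[u']|^qdx&\lesssim h^{(2n_3+1)(1-q)}\,\Gamma K^{-2(1-q)-\alpha}+K^{-1/2}\\
&\lesssim h^{(1-q)/2}\,\Gamma(K')^{-2(1-q)-\alpha}.
\end{align*}
For small $h$ this is d).

\medskip\noindent\emph{Step 5. The size of the increment.} By \eqref{cell1} and \eqref{hat}, on an active cell and in the original variables, $|\nabla^k(u'-u_1)|\lesssim h^{-1}G^3a_Q(K')^k$ for $k\leq2$. Since $a_Q^2\lesssim a_Q^q$, \eqref{sumb} and interpolation give
\[
\|u'-u_1\|_{H^s}^2\lesssim h^{-2}G^6(K')^{2s}\lambda^d\sum_jb_j\lesssim h^{-12n_3}\,\Gamma K^{2s-2-\alpha}.
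\]
Moreover $\|u'-u\|_{L^{p+1}}^{p+1}\lesssim(K')^2\|u'-u\|_{L^2}^2$, by b). With \eqref{u1} and the choice of $L$, this proves \eqref{increment}.
\end{proof}

\begin{coro}\label{limit}
Let $\nu_0=\alpha/8$ and let $h$ be small. Let $v\in\mathcal C([0,T];H^\infty)$ be an $(h,\Gamma)$-subsolution whose defect set has its $3h$-neighbourhood in $\cO$. Then there is a solution $u\in\mathcal C([0,T];H^{1+\nu_0}\cap L^{p+1})$ of \eqref{nls}, equal to $v$ outside $\cO$, such that for all $t$ and $0\leq s\leq1+\nu_0$
\[
\|u-v\|_{H^s}^2\lesssim\Gamma K^{2s-2-\alpha/2},\qquad\|u-v\|_{L^{p+1}}^{p+1}\lesssim\Gamma K^{-\alpha/2}.
\]
\end{coro}

\begin{proof}
Since $h'\leq h/2$, we can iterate Proposition \ref{step}. This gives $(h_n,\Gamma)$-subsolutions $u_n$. By \eqref{increment} they converge in $\mathcal C([0,T];H^{1+\nu_0}\cap L^{p+1})$, with the stated bounds. By a) and b), $|\cV[u_n]|\lesssim K_n^2/h_n$. Then d) gives
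\[
\sup_t\big\|\cL u_n-\omega|u_n|^{2m}u_n\big\|_{L^1}=\sup_t\|\cV[u_n]u_n\|_{L^1}\lesssim h_n^{-2}\,\Gamma K_n^{-\alpha}\longrightarrow0 .
\]
Hence the limit solves \eqref{nls}.
\end{proof}

\section{The flexibility argument}\label{SProofs}

\subsection{Proof of Theorem \ref{thm3}}

We may assume that $\cO$ is open and $\cO\Subset(0,T)\times M^d$. Since $V$ is real, $\mu[v]=0$. For small $h$, the function $v$ is an $(h,K^{1/2})$-subsolution, with $\Sigma=\supp V$ and $J=0$. Corollary \ref{limit} gives a solution with $\|u-v\|_{H^{1/2}}^2\lesssim K^{-1/2}$. It remains to take $h$ small. \qed

\subsection{Proof of Theorem \ref{thm2}}

We may assume that $f(0)\neq0$. Let $v_0$ and $W$ be given by Lemma \ref{linear}, with accuracy $\delta/2$. Let $\chi_1\in\mathcal C_0^\infty((0,T))$, and let $\chi_2$ be equal to $0$ on $[0,1]$ and to $1$ on $[2,+\infty)$, both with values in $[0,1]$. For small $\eps>0$, set
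\[
V=W-\omega\chi_1(t)\,\chi_2(|v_0|/\eps)\,|v_0|^{2m}.
\]
This real potential is smooth, has compact support in $\{0<t<T,\ |v_0|\geq\eps\}$, and is bounded in $L^\infty_tW^{d,\infty}_x$ uniformly in $\eps$ and $\chi_1$.

The function $v_0$ solves \eqref{nlsV} up to an error which is $O(\eps^{2m-d}+\|1-\chi_1\|_{L^1})$ in $L^1_tH^d_x$. We choose $\chi_1$ so that this is $O(\eps^2)$. Since $H^d$ is an algebra, Gronwall's lemma gives an exact solution $v\in\mathcal C([0,T];H^\infty)$ of \eqref{nlsV} with $v(0)=f(0)$ and $\sup_t\|v-v_0\|_{H^d}=O(\eps^2)$. For small $\eps$ it does not vanish on $\supp V$. Theorem \ref{thm3}, with $\cO\Subset(0,T)\times M^d$, concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm1}}

\noindent\emph{Proof of ii).} Choose a continuous path of constant mass on $[0,\delta/2]$ which starts at $\bar f$, stays within $\delta/2$ of $\bar f$ in $L^2$, and ends outside $H^1$. The defocusing energy, extended by $+\infty$ outside $X$, is lower semicontinuous on $L^2$. So Theorem \ref{thm2} gives a strong solution $w$ with $w(0)=\bar f$, $\sup_t\|w(t)-\bar f\|_{L^2}<\delta$ and $H(w(\delta/2))>E$. Let $t_*$ be the first time at which $H(w(t))=E$, and take $u(t)=\overline{w(t_*-t)}$.

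\medskip\noindent\emph{Proof of i).} Let $u_c=c\,e^{-i\omega c^{2m}t}$, where $c>0$ is so small that $H(u_c)<\min e$. We work on the time interval $[-1,T+1]$, and first prove the following claim.

\smallskip
\emph{Let $\mathcal B\subset\T^d$ be a ball and let $a\in\mathcal C_0^\infty((-1,T+1))$ be nonnegative. There is a sequence of strong solutions $u$, equal to $u_c$ for $x\notin\mathcal B$, along which, uniformly in $t$,}
\begin{equation}\label{filler}
\tfrac12\|\nabla u(t)\|_{L^2}^2\to a(t)^2,\qquad\|u(t)-u_c(t)\|_{L^{p+1}}\to0 .
\end{equation}

Assume that $\mathcal B$ is centred at $0$. Put $r=|x|$, $k=hK$, $\ell=k^{-1/d}$ and $\theta=kr-k^2t$. Let $\beta\in\mathcal C_0^\infty((1,2))$ be nonnegative, with $c^2\int_{\R^d}\beta(|x|)^2dx=2$, and let $b=k^{-1/2}a(t)\beta(r/\ell)$. Define $U=\sqrt\rho\,e^{i\phi}$ by
\[
Y=\frac{2b\sin\theta}{k}\,\frac xr,\qquad\rho=1+\dv Y,\qquad2\rho\nabla\phi=-\partial_tY,\qquad\phi=0\ \text{ for }r\geq2\ell .
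\]
This is possible because $Y$ is radial, and it gives $\mu[U]=0$. With $\eps=k^{-3/2+1/d}$, we have
\[
\tfrac12\log\rho=b\cos\theta-b^2\cos^2\theta+O(\eps),\qquad k^{-1}\partial_r\phi=b\cos\theta-2b^2\cos^2\theta+O(\eps).
\]
The remainders are functions of $(t,r/\ell,\theta)$, periodic in $\theta$, which are $O(\eps)$ with all their derivatives. We integrate the second relation in $r$, treating its oscillating part by repeated integrations by parts. Since $b^3=O(\eps)$, this gives
\[
U=(1+be^{i\theta})\,e^{\psi_1+\psi_2},\qquad\psi_1\in S(\eps,k),
\]
where $\psi_2$ is a function of $(t,x/\ell)$ which is $O(\ell)$ with all its derivatives. Now $\cL(be^{i\theta})=O(k^{1/2+1/d})$. By \eqref{pert}, the function $v=u_cU$ satisfies $\cV[v]=O(k^{1/2+1/d})$. This defect is supported in $r\leq2\ell$, so
\[
\sup_t\int|\cV[v]|^qdx\lesssim k^{-1/2+1/d}\leq k^{-1/6}.
\]
Hence $v$ is an $(h,1)$-subsolution for small $h$. As $|\nabla U|=kb+O(1)$ in $r\leq2\ell$ and $U\to1$ uniformly, $v$ satisfies \eqref{filler} when $h\to0$. Corollary \ref{limit}, with $\Gamma=1$, gives an exact solution whose distance to $v$ in $\mathcal C_tX$ tends to $0$. The claim is proved.

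Now choose balls $\mathcal B_j$ with disjoint closures. Modifications of $u_c$ in different balls do not interact, and their contributions to the energy add up. Start from $u^0=u_c$. Assume that $u^j$ is a strong solution, equal to $u_c$ outside $\mathcal B_1\cup\dots\cup\mathcal B_j$, and that $e_j=e-H(u^j)$ is positive on $[0,T]$. Apply the claim in $\mathcal B_{j+1}$, with $a^2$ uniformly close to $e_j/2$ on $[0,T]$. We obtain a strong solution $u^{j+1}$ such that, on $[0,T]$,
\[
\tfrac13e_j\leq e_{j+1}\leq\tfrac23e_j,\qquad\|u^{j+1}-u^j\|_X\lesssim(\max e_j)^{1/2}.
\]
The sequence $u^j$ converges in $\mathcal C([0,T];X)$ to a strong solution whose energy is $e$. \qed

\appendix
\section{Appendix}

We prove here the linear statement used for Theorem \ref{thm2}. It is a variant, for whole paths and with arbitrary potentials as controls, of the approximate controllability results of \cite{BP}.

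\begin{lemm}\label{linear}
Let $f\neq0$ be as in Theorem \ref{thm2}, and let $\delta>0$. There is a real $W\in\mathcal C_0^\infty((0,T)\times M^d)$ such that the solution of $\cL v_0=Wv_0$, $v_0(0)=f(0)$, does not vanish on $\supp W$ and satisfies $\sup_t\|v_0-f\|_{L^2}<\delta$.
\end{lemm}

\begin{proof}
Closeness is understood in $\mathcal C([0,T];L^2)$. Let $\varpi=1$ on $\T^d$ and $\varpi=e^{-|x|^2}$ on $\R^d$.

\emph{Step 1.} At the points $t_j$ of a fine subdivision, write $f(t_j)=\sqrt{\rho_j}e^{i\sigma_j}$, with bounded measurable phases such that $|\sigma_{j+1}-\sigma_j|\leq\pi$. If $(\rho,\sigma)$ is a convex combination of two consecutive pairs, then pointwise
\[
|\sqrt\rho e^{i\sigma}-f(t_j)|\leq(1+\pi)|f(t_{j+1})-f(t_j)|.
\]
Regularize the finitely many $\rho_j$, $\sigma_j$, and interpolate smoothly in time. We find that $f$ is arbitrarily close to a path $\sqrt\rho e^{i\sigma}$, where $\rho>0$ and $\sigma$ are smooth and $\int\rho\,dx$ is constant. We may also arrange that, outside a compact set, $\sigma=0$ and $\rho$ is a fixed multiple of $\varpi$.

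\emph{Step 2.} There is a smooth compactly supported field $F$ with $\partial_t\rho+\dv(\rho(2\nabla\sigma+F))=0$. Each component of $F$ is a difference of two squares. So $F=\sum_{k=1}^{2d}a_k^2e_k$, where the $a_k$ are smooth with compact support and the $e_k$ are the basis vectors and their opposites. For a large integer $\lambda$, put $\theta_k=2\pi k(\lambda e_k\cdot x-\lambda^2t)$ and
\[
\Phi=\lambda^{-1/2}\sum_k\frac{\sqrt2\,a_k}{2\pi k}\sin\theta_k,\qquad Y=\lambda^{-3/2}\rho\sum_k\frac{\sqrt2\,a_k}{2\pi k}\,e_k\sin\theta_k,\qquad\rho_\lambda=\rho+\dv Y .
\]
Then $\partial_t\rho_\lambda+\dv(\rho_\lambda\nabla(2\sigma+\Phi))=\dv E_\lambda$, where
\[
E_\lambda=\partial_tY+\rho\nabla\Phi+(\dv Y)\nabla(2\sigma+\Phi)-\rho F .
\]
The field $E_\lambda$ is bounded, has a fixed compact support, and tends weakly to $0$, uniformly in $t$.

Solve $\dv(\rho_\lambda\nabla\Theta)=-\dv E_\lambda$ in $H^1(\varpi\,dx)$, with $\int\Theta\varpi\,dx=0$. The solution is smooth in $(t,x)$. It is bounded in $H^1(\varpi\,dx)$, and along any sequence $(\lambda,t_\lambda)$ its weak limits vanish. The embedding into $L^2(\varpi\,dx)$ is compact, so $\Theta\to0$ in this space, uniformly in $t$. Therefore
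\[
v_1=\sqrt{\rho_\lambda}\,e^{i\sigma+i(\Phi+\Theta)/2}
\]
is close to $f$. It is smooth, bounded in $H^1$, does not vanish, and satisfies $\mu[v_1]=0$. Hence $\cL v_1=W[v_1]v_1$. On $\R^d$, cutting off $v_1$ at a large radius $R$ creates an error $O(1/R)$ in $L^2$. By unitarity, there is a smooth real potential $W_1$, compactly supported in $x$, such that the solution of $\cL v=W_1v$, $v(0)=f(0)$, is close to $f$.

\emph{Step 3.} By the Lie--Trotter formula, this solution is close to the one obtained by alternating multiplications by $e^{-i\tau W_1(j\tau)}$ and free evolutions of small duration $\tau$. We modify the multiplications one after the other. Let $w_j\in H^\infty$ be the state reached at time $j\tau$. Replace $\tau W_1(j\tau)$ by $\varphi_j=\tau W_1(j\tau)\chi_j$, where the cutoff $\chi_j\in\mathcal C_0^\infty(\{w_j\neq0\})$ makes $\|(1-\chi_j)w_j\|_{L^2}$ as small as we wish.

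Then replace the multiplication by the potential $\eps^{-1}\beta((t-j\tau)/\eps)\varphi_j$, where $\beta\in\mathcal C_0^\infty((0,1))$ is nonnegative with integral one. As $\eps\to0$, the solution on $[j\tau,j\tau+\eps]$ differs from $w_j\exp(-i\varphi_j\int_0^{(t-j\tau)/\eps}\beta)$ by $o(1)$ in $H^d$. In particular it does not vanish on $\supp\varphi_j$. The sum of these potentials is the required $W$.
\end{proof}

\end{document}
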